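\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\rk}{rk}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}

\title{Infinitesimal transformations of connected groups\\ of diffeomorphisms and bisections\footnote{2020 AMS subject classification: Primary 22E65, 58D05, Secondary 22A22, 57S05, 54F45.\newline Keywords: Hilbert's fifth problem, diffeomorphism groups, local Lie groupoids, singular subalgebroids}}
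\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent Bochner and Montgomery solved Hilbert's fifth problem for locally compact groups of diffeomorphisms. We study the existence of infinitesimal transformations without local compactness, for groups of diffeomorphisms of a closed $n$-manifold and, more generally, of bisections of a local Lie groupoid.\\
\noindent If $r>50(n+k)$, then the $C^k$-closure of any group of $C^r$ transformations contains at least as many independent flows as the covering dimension of the group in the uniform topology. In particular, it contains a flow if the group is connected and non-trivial. The same holds for $r=k=\omega$, so the dimension of a closed group of analytic diffeomorphisms is that of its Lie algebra. The statement is false for $r<(n-1)/2$. It is also false for $r=k=\infty$: already the circle carries a non-trivial closed connected group of smooth diffeomorphisms containing no flow.
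\end{abstract}

\tableofcontents

\section{Introduction}

A singular foliation, or more generally a singular subalgebroid of a Lie algebroid $A$, is a space of infinitesimal transformations. Its flows are bisections of a Lie groupoid integrating $A$, and they are the building blocks of the holonomy groupoid \cite{AS,Zambon}. Tribouillard and Zambon \cite{TZ} recently showed that a local Lie groupoid suffices for this construction, so that $A$ need not be integrable.\\

This paper goes in the opposite direction. We start from a group of bisections, for instance a group of diffeomorphisms, and ask whether it has any infinitesimal transformations at all. Each element of the group is differentiable, but on the group itself we make only a topological assumption, such as connectedness. This is a version of Hilbert's fifth problem, in the setting of infinite groups that Hilbert mentions after stating it \cite{Hilbert}. We show that the answer is positive in high finite regularity and in the analytic category, and negative in low regularity and in the $C^\infty$ category.

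\subsection*{Background: continuous groups and their flows}

\textbf{Locally compact groups.}\quad For these groups the question has a classical answer.

\begin{theorem*}[\cite{BM,Kuranishi}]
A locally compact group acting continuously and effectively by $C^1$ diffeomorphisms on a connected manifold is a Lie group.
\end{theorem*}

Such a group therefore has exactly as many independent one-parameter subgroups as its topological dimension. Local compactness can be replaced by other finiteness assumptions. An arcwise connected subgroup of a Lie group is a Lie subgroup \cite{Yamabe,Goto}, and a locally arcwise connected group whose compact metrizable subsets have bounded dimension is a Lie group \cite{GP}.\\

\textbf{Infinite-dimensional groups.}\quad Without such assumptions, connectedness need not produce one-parameter subgroups. The standard example is the group $L^2([0,1],\Z)$ of integer-valued functions, which is closed and arcwise connected in the Hilbert space $L^2([0,1])$, but contains no line. In nuclear vector spaces this cannot happen, by the work of Banaszczyk \cite{Banaszczyk}. For non-abelian groups, general results on closed subgroups usually start from differentiable curves and often require the exponential map to be a local diffeomorphism, see \cite{Neeb} and \cite[Corollary 9.3.4]{GN}. Diffeomorphism groups do not have the latter property.\\

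\textbf{Groups of diffeomorphisms.}\quad The correspondence between diffeomorphism groups and singular foliations likewise starts from groups connected by isotopies \cite{Stefan,Rybicki}. In dynamics, flows have been found in the closure of certain non-discrete pseudogroups by renormalizing near a fixed point \cite{Nakai,Rebelo}. Neither approach applies to a general symmetry group, and such groups can be wild. For example, the automorphism group of a foliation need not be a Lie group \cite{MNR}, and that of a Poisson structure need not be locally path-connected \cite{Marcut}.

\subsection*{Main results: groups that are not locally compact}

Let $\Gamma$ be a group of bisections of a Lie groupoid over a closed manifold $M$. The reader may keep in mind the pair groupoid, for which $\Gamma$ is a group of diffeomorphisms and $A=TM$. A $C^k$ section of $A$ is an \textbf{infinitesimal transformation} of $\Gamma$ of class $C^k$ if its flow lies in the $C^k$-closure of $\Gamma$. We write $\rk_k\Gamma$ for the maximal number of linearly independent ones, and $\dim\Gamma$ for the covering dimension of $\Gamma$ in the topology of \emph{uniform} convergence. These notions also make sense for local groups of bisections of a local Lie groupoid, hence for non-integrable $A$. The main result is the following, see Theorem \ref{thm: main}.

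\begin{theorem*}
Let $\Gamma$ be a (local) group of $C^r$ bisections over a closed $n$-manifold. Suppose that $1\le k<\infty$ and $r>50(n+k)$, or that the groupoid is analytic and $r=k=\omega$. Then
\[
\dim\Gamma\le \rk_k\Gamma.
\]
In particular, if $\Gamma$ is non-trivial and connected in the uniform topology, then it has a non-zero infinitesimal transformation of class $C^k$.
\end{theorem*}

The group is not assumed to be closed, to be finite-dimensional, or to contain an arc. For closed groups of analytic transformations the inequality is an equality (Corollary \ref{cor: closed analytic}). Moreover, any group of analytic bisections determines a singular subalgebroid, which is non-zero unless the group is zero-dimensional (Corollary \ref{cor: subalgebroid}).\\

In contrast with the locally compact case, the number of derivatives must grow linearly with $n$. Also, one cannot pass from all finite $k$ to $k=\infty$. This is the content of Theorems \ref{thm: threshold} and \ref{thm: no flows}.

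\begin{theorem*}
Let $M$ be a closed manifold of dimension $n\ge1$.
\begin{itemize}
\item If $1\le r<(n-1)/2$, there is a non-trivial arcwise connected subgroup of $\Diff^r(M)$ whose closure in the homeomorphism group has no non-trivial one-parameter subgroup.
\item There is a non-trivial subgroup of $\Diff^\infty(M)$, closed and connected in the $C^\infty$ topology, that contains no non-trivial flow.
\end{itemize}
\end{theorem*}

We have not optimized the constant $50$, and we do not determine the exact threshold for $r$. We also do not claim that the flows generate a dense subgroup of the closure.\\

We outline the proof of the main result. In a locally compact group, one takes $g_j\to1$ and extracts a limit of the directions of the $g_j$. Here this fails, because the $g_j$ may oscillate faster and faster. Instead, we fix one small element $v$ lying on a continuum $C$ through the identity, and we extract approximate roots of $v$. If $C$ has size $\varepsilon$ and many bounded derivatives, then up to an error $\varepsilon^2$ it is described by $d$ coordinates, where $d$ is a very small power of $1/\varepsilon$. A fixed point theorem gives a continuum of words of length $O(d^2)$ in $C$ that runs almost straight in the direction of $v$. These words are so short that non-commutativity is negligible. An initial piece of the new continuum has size $\varepsilon^{3/2}$, and we iterate in the manner of Nash and Moser. Finally, dimension theory supplies the continua.

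The use of a fixed point theorem goes back to the proof of Yamabe's theorem \cite{Yamabe,Goto}. The principle that fast finite-dimensional approximation can replace local compactness is Banaszczyk's, in the abelian case \cite{Banaszczyk}.\\

The plan of the paper is the following. In \S\ref{sect: preliminaries}, we set up local groups of bisections and estimate long products. In \S\ref{sect: construction}, we construct infinitesimal transformations out of continua. In \S\ref{sect: dimension}, we prove the main theorem and relate it to singular subalgebroids. The counterexamples are in \S\ref{sect: examples}.\\

\noindent{\bf Notation:} Throughout, $M$ is a closed manifold of dimension $n\ge1$, and $G\rightrightarrows M$ is a local Lie groupoid with source $s$, target $t$ and Lie algebroid $A=\ker ds|_M$, with the conventions of \cite{FM,TZ}. Global Lie groupoids are denoted $\mathcal G$ and are assumed Hausdorff and second countable. Whenever the class $C^\omega$ is involved, $M$, $G$ and all auxiliary choices are real-analytic; such choices exist by \cite{Grauert}. A \emph{continuum} is a non-empty compact connected metric space, and it is \emph{non-degenerate} if it has more than one point. For a norm $|\cdot|$ and a set $C$, we put $|C|:=\sup_{u\in C}|u|$. The symbol $\lesssim$ denotes an inequality up to a constant that depends only on the fixed data and on the norms involved.

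\section{Preliminaries}\label{sect: preliminaries}

We first write bisections close to the unit as sections of $A$. We then compare their products with their sums, and recall what we need from topology.

\subsection{Local groups of bisections}

Realize $A$ as a subbundle of a trivial bundle $M\times\R^q$, and choose finitely many vector fields $V_i$ spanning $TM$. For a vector-valued function $u$ on $M$, set
\[
|u|_l:=\max_{|I|\le l}\ \sup_M|V_Iu|,\qquad V_I:=V_{i_1}\cdots V_{i_m}\text{ for }I=(i_1,\dots,i_m).
\]
Let $E^l$ be the space of $C^l$ sections of $A$, for $l=0,1,\dots,\infty,\omega$. We use the interpolation inequality
\begin{equation}\label{eq: interpolation}
|u|_j\lesssim|u|_i^{\frac{l-j}{l-i}}\,|u|_l^{\frac{j-i}{l-i}}\qquad(i\le j\le l,\ i<l)
\end{equation}
and two standard consequences \cite[\S II.2.2]{Hamilton}. First, $|fg|_l\lesssim|f|_l|g|_0+|f|_0|g|_l$. Second, $|F(\cdot,f)|_l\lesssim|f|_l$ if $F$ is smooth, $F(\cdot,0)=0$ and $|f|_0$ is bounded.\\

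Choose a diffeomorphism $\chi$ from a neighbourhood of the zero section of $A$ onto a neighbourhood of $M$ in $G$, which maps $A_x$ to $s^{-1}(x)$ and $0_x$ to $x$, and whose fibre derivative at $0_x$ is the identity. A $C^1$-small section $u$ defines the bisection $b_u:=\chi\circ u$ and the diffeomorphism $\varphi_u:=t\circ b_u$. We identify $u$ with $b_u$, so that the unit bisection is $0$. Product and inverse are given by
\[
b_{u*v}(x)=b_u(\varphi_v(x))\,b_v(x),\qquad b_{u^{-1}}(\varphi_u(x))=b_u(x)^{-1},
\]
and they are continuous in $E^l$ for $1\le l\le\infty$. Fix an open neighbourhood $\mathcal U=\mathcal U^{-1}$ of $0$ in $E^1$, so small that products of three of its elements are defined and associative. The flow of $X\in E^1$ is the family of bisections $\exp(\tau X)$ obtained by moving $M$ along the right-invariant vector field $\overrightarrow X$.

In the analytic case, let $M_\sigma:=\{\exp_x(i\xi)\mid \xi\in T_xM,\ |\xi|<\sigma\}$ be the Grauert tube of an analytic Riemannian metric inside a complexification of $M$ \cite{GS}. The radius $\sigma$ is always taken below a fixed small constant. We write $\|u\|_\sigma$ for the supremum over $M_\sigma$ of the holomorphic extension of $u$, and $\|u\|_\sigma=\infty$ if there is no such extension. A sequence \emph{converges in $C^\omega$} if it converges for some norm $\|\cdot\|_\sigma$.

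\begin{definition}\label{def: local group}
Let $1\le k\le r$, where the values $\infty$ and $\omega$ are allowed. A \textbf{local group of $C^r$ bisections} is a subset $\Gamma=\Gamma^{-1}$ of $\mathcal U\cap E^r$ with $0\in\Gamma$ and $(\Gamma*\Gamma)\cap\mathcal U\subset\Gamma$. Its \textbf{$C^k$-closure} $\overline\Gamma{}^k$ is the smallest local group of $C^k$ bisections that contains $\Gamma$ and is closed in $\mathcal U$ under limits of $C^k$-convergent sequences.

A section $X\in E^k$ is an \textbf{infinitesimal transformation of class $C^k$} of $\Gamma$ if $\exp(\tau X)\in\overline\Gamma{}^k$ for all small $|\tau|$. The dimension of the linear span of these sections is denoted $\rk_k\Gamma$.
\end{definition}

For $k\le\infty$, the set $\overline\Gamma{}^k$ is just the closure of $\Gamma$ in $\mathcal U\cap E^k$. If $\Gamma$ is a group of bisections of a global Lie groupoid $\mathcal G$, we use the same definitions with the closure taken in the group of all $C^k$ bisections. In that case $\Gamma\cap\mathcal U$ is a local group, whose infinitesimal transformations are infinitesimal transformations of $\Gamma$.

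\subsection{Long products}

A \textbf{word} in $u_1,\dots,u_N$ is a product $w=u_N^{e_N}*\dots*u_1^{e_1}$ with $e_i=\pm1$. It is essential that the constants below do not depend on the length $N$.

\begin{lemma}\label{lemma: words}
There is $\rho>0$ with the following property. If $S:=\sum_i|u_i|_1\le\rho$, then the word $w$ is defined, lies in $\mathcal U$, does not depend on the bracketing, and
\[
|w|_l\lesssim\sum_i|u_i|_l\quad(1\le l<\infty),\qquad\Big|w-\sum_ie_iu_i\Big|_0\lesssim S^2.
\]
\end{lemma}

\begin{proof}
Take $x\in M$ and small $a,b\in\R^q$. Let $b'$ be the orthogonal projection of $b$ to $A_x$, and $a'$ that of $a$ to $A_{t(\chi(b'))}$. The smooth map
\[
\mu(x,a,b):=\chi^{-1}\big(\chi(a')\chi(b')\big)+(a-a')+(b-b')
\]
satisfies $\mu(x,a,0)=a$, $\mu(x,0,b)=b$ and $u*v=\mu(\cdot,u\circ\varphi_v,v)$. By Taylor's formula, there is a smooth family of bilinear maps $\beta$ such that
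\begin{equation}\label{eq: product}
u*v=u\circ\varphi_v+v+\beta(\cdot,u\circ\varphi_v,v)[u\circ\varphi_v,v].
\end{equation}

We claim that, for $l\geq 1$ and $|v|_1$ small independently of $l$,
\begin{equation}\label{eq: composition}
|f\circ\varphi_v^{\pm1}|_l\le|f|_l+K_l\big(|f|_l|v|_1+|f|_1|v|_l\big).
\end{equation}
Indeed, $V_i(f\circ\varphi_v)=\sum_j(\delta_{ij}+a_{ij})(V_jf)\circ\varphi_v$, where $a_{ij}$ is a smooth function of the $1$-jet of $v$ vanishing on the zero jet. In particular $|a_{ij}|_m\lesssim|v|_{m+1}$. By induction, $V_I(f\circ\varphi_v)-(V_If)\circ\varphi_v$ is a sum of terms
\[
\big((V_{I_0}f)\circ\varphi_v\big)\,(V_{I_1}a)\cdots(V_{I_p}a),\qquad p\ge1,\quad|I_0|\ge1,\quad\textstyle\sum_{m}|I_m|=|I|.
\]
Interpolating each factor between the orders $1$ and $|I|\le l$ bounds such a term by a multiple of $(|f|_l|v|_1)^\theta(|f|_1|v|_l)^{1-\theta}$ for some $\theta\in[0,1]$. This proves \eqref{eq: composition} for $\varphi_v$. For $\varphi_v^{-1}$, expand in the same way the identity $V_I(f\circ\varphi_v^{-1})=(V_I'f)\circ\varphi_v^{-1}$, where $V_i':=\varphi_v^*V_i=\sum_j(\delta_{ij}+a_{ij}')V_j$ and the $a_{ij}'$ are functions of the same kind as the $a_{ij}$.

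From \eqref{eq: product} and \eqref{eq: composition} we obtain, with new constants,
\begin{align}
|u*v|_l&\le|u|_l+|v|_l+K_l\big(|u|_l|v|_1+|u|_1|v|_l\big),\label{eq: tame}\\
|u*v-u-v|_0&\lesssim|u|_1|v|_1.\label{eq: quadratic}
\end{align}
The function $u^{-1}\circ\varphi_u$ has the form $F(\cdot,u)$ with $F(\cdot,0)=0$. Hence $|u^{-1}|_l\lesssim|u|_l$ by \eqref{eq: composition}, and $|u^{-1}+u|_0\lesssim|u|_1^2$ by \eqref{eq: quadratic}. So we may assume that all $e_i=1$.

Let $w_i:=u_i*w_{i-1}$ and $w_0:=0$. By \eqref{eq: tame}, we have $1+2K_1|w_i|_1\le\prod_{j\le i}(1+2K_1|u_j|_1)$, so $|w_i|_1\le2S$ if $\rho$ is small. The same bound holds for every subword, which gives the first three assertions. Next, \eqref{eq: tame} yields
\[
|w_i|_l\le(1+K_l|u_i|_1)|w_{i-1}|_l+(1+2K_lS)|u_i|_l,
\]
whence $|w|_l\le e^{K_lS}(1+2K_lS)\sum_i|u_i|_l$. The last estimate follows by summing \eqref{eq: quadratic} over $i$.
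\end{proof}

\begin{lemma}\label{lemma: analytic words}
In the analytic case, the following hold.
\begin{enumerate}[(a)]
\item $\|u\|_{(1-\theta)\sigma}\le|u|_0^\theta\,\|u\|_\sigma^{1-\theta}$ for $0<\theta<1$.
\item There is a constant $K$, independent of $\sigma$ and $N$, such that $\|w\|_{\sigma-KS}\le KS$ for every word $w$ with $S:=\sum_i\|u_i\|_\sigma\le\sigma/2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
A unit speed geodesic $\gamma$ extends holomorphically to a strip, by $\gamma(a+ib)=\exp_{\gamma(a)}(ib\gamma'(a))$. Hence (a) is Hadamard's three lines theorem for $u\circ\gamma$.

For (b), note that $\exp_x(i\xi)\mapsto|\xi|$ is a Lipschitz function, and that $\varphi_u$ moves the points of $M_\sigma$ by $O(\|u\|_\sigma)$. Let $K'$ be large and $x\in M_{\sigma-K'\|u\|_\sigma}$. In a holomorphic chart, the Cauchy estimates show that $y\mapsto x+y-\varphi_u(y)$ is a contraction of a ball of radius $O(\|u\|_\sigma)$ around $x$. Its fixed point extends $\varphi_u^{-1}$ holomorphically, so $\|u^{-1}\|_{\sigma-K'\|u\|_\sigma}\le K'\|u\|_\sigma$. We may therefore assume that all $e_i=1$. Put $\sigma':=\sigma-KS$ with $K$ large. If $\|w_{i-1}\|_{\sigma'}\le2S$, then $\varphi_{w_{i-1}}$ maps $M_{\sigma'}$ into $M_\sigma$, and \eqref{eq: product} gives $\|w_i\|_{\sigma'}\le\|w_{i-1}\|_{\sigma'}+2\|u_i\|_\sigma$. The claim follows by induction.
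\end{proof}

The next lemma turns infinitesimal elements of a local group into flows. We set $\omega+1:=\omega$.

\begin{lemma}\label{lemma: flows}
Let $1\le k<\infty$ or $k=\omega$, and let $H$ be a local group of $C^{k+1}$ bisections. Suppose that $v_j\in H$, that $N_j\to+\infty$ are real numbers, and that $N_jv_j\to X$ in $C^{k+1}$. Then $X$ is an infinitesimal transformation of $H$ of class $C^k$.
\end{lemma}

\begin{proof}
For small $\tau\ge0$, the powers $w_j:=v_j^{\lfloor\tau N_j\rfloor}$ lie in $H$. By the two previous lemmas, they are bounded in $E^{k+1}$, respectively on a fixed tube. For small $w$, we have uniformly
\[
(v_j*w)(x)=w(x)+N_j^{-1}\,\partial_a\mu(x,0,w(x))\,X\big(t\chi(w(x))\big)+o(N_j^{-1}).
\]
This is Euler's scheme, with step $1/N_j$, for the Lipschitz vector field $\overrightarrow X$ written in the chart $\chi$. By Gr\"onwall's inequality, $w_j\to\exp(\tau X)$ uniformly. By \eqref{eq: interpolation}, respectively Lemma \ref{lemma: analytic words}(a), the convergence holds in $C^k$. Negative times are obtained by inversion.
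\end{proof}

\subsection{Continua and dimension}

The following is a parametrized form of Brouwer's fixed point theorem.

\begin{theorem}[\cite{Browder}]\label{thm: Browder}
Let $Q\subset\R^d$ be a cube and $F\colon[0,1]\times Q\to Q$ a continuous map. The set $\{(\tau,y)\mid F(\tau,y)=y\}$ contains a continuum meeting both $\{0\}\times Q$ and $\{1\}\times Q$.
\end{theorem}

We also use the following classical facts on separable metrizable spaces, see \cite[Chapters II, III, VI]{HW} and \cite[Chapters IV, V]{Nadler}.
\begin{enumerate}[(T1)]
\item A subset of a countable union of compact sets of dimension at most $p$ has dimension at most $p$.
\item If $Y$ is compact and no fibre of a continuous map $Y\to\R^p$ contains a non-degenerate continuum, then $\dim Y\le p$.
\item A connected space with more than one point has dimension at least $1$.
\item Each point of a non-degenerate continuum lies in non-degenerate subcontinua of arbitrarily small diameter.
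\item The subcontinua of a compact metric space form a compact space for the Hausdorff distance.
\end{enumerate}

\section{Construction of infinitesimal transformations}\label{sect: construction}

The goal of this section is Proposition \ref{prop: tangent}: a small continuum through the unit is almost contained in the set of infinitesimal transformations. First, we straighten a continuum using sums. Second, we replace the sums by products and iterate.

\subsection{Straightening a continuum}

The following lemma is in the spirit of the Hobby--Rice theorem \cite{HR}. The number of summands depends only on $d$, however irregular $C$ may be.

\begin{lemma}\label{lemma: straightening}
Let $C\ni0$ be a continuum in a Banach space $E$, let $w$ lie in the convex hull of $C$, and let $P\colon E\to\R^d$ be a bounded linear map. Put $D:=2d(d+2)$. There is a continuum $Z\subset[0,1]\times C^D$, projecting onto $[0,1]$, on which the function
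\[
(\tau,c_1,\dots,c_D)\mapsto P(c_1+\dots+c_D-\tau w)
\]
is constant.
\end{lemma}

\begin{proof}
If $P(C)=0$, take $Z=[0,1]\times\{0\}$. Otherwise, since we can add summands equal to $0$, we may assume that $P(C)$ spans $\R^d$. Choose $f_1,\dots,f_d\in C$ maximizing $|\det(Pf_1,\dots,Pf_d)|$, and change coordinates so that $Pf_1,\dots,Pf_d$ is the standard basis. By Cramer's rule, $P$ maps $C$ into $[-1,1]^d$. The same then holds for the closed convex hull $\widehat C$ of $C$, which is compact.

Fix $\eta>0$. As $C$ is connected, there are polygonal paths $\gamma_i\colon[0,1]\to\widehat C$ from $0$ to $f_i$ staying within $\eta$ of $C$. Extend $\gamma_i$ by $0$ to $(-\infty,0]$ and by $f_i$ to $[1,\infty)$. Let $T:=d+2$ and $Q:=[0,2T]^d$. For $y\in Q$, consider the sum of $D$ terms
\[
\ell(y):=\sum_{i=1}^d\sum_{m=0}^{2T-1}\gamma_i(y_i-m)=\sum_{i=1}^d\Big(\lfloor y_i\rfloor f_i+\gamma_i\big(y_i-\lfloor y_i\rfloor\big)\Big).
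\]
Each coordinate of $P\ell(y)-y$ has absolute value at most $d+1$. Therefore
\[
F(\tau,y):=(T,\dots,T)+y-P\ell(y)+\tau Pw
\]
maps $[0,1]\times Q$ to $Q$. Take a continuum of fixed points as in Theorem \ref{thm: Browder}, and let $Z_\eta\subset[0,1]\times\widehat C^D$ be its image under $(\tau,y)\mapsto\big(\tau,(\gamma_i(y_i-m))_{i,m}\big)$. It projects onto $[0,1]$, and the function in the statement equals $(T,\dots,T)$ on it. By (T5), the $Z_\eta$ have a Hausdorff limit $Z$ along a sequence $\eta\to0$. This continuum has the same two properties and lies in $[0,1]\times C^D$.
\end{proof}

\begin{corollary}\label{cor: roots}
Let $H$ be a local group of $C^l$ bisections, $1\le l<\infty$, and let $C\subset H$ be a continuum in $E^l$ containing $0$. Let $P\colon E^l\to\R^d$ be bounded and linear, put $D:=2d(d+2)$, and assume that $2D|C|_1\le\rho$. Given $v\in C$ and $\lambda\in[0,1]$, there are a continuum $C'\subset H$ in $E^l$ containing $0$ and a point $v'\in C'$ such that:
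\begin{enumerate}[(i)]
\item each $w\in C'$ is a word of length $2D$ in elements of $C$;
\item each $w\in C'$ can be written as $w=\tau\lambda v+e+e'$ with $\tau\in[0,1]$, and with $\tau=1$ when $w=v'$. Here $|e'|_0\lesssim(D|C|_1)^2$, while $e\in\ker P$ is a linear combination of $2D+1$ elements of $C$ with coefficients in $[-1,1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $Z$ be the continuum given by Lemma \ref{lemma: straightening} for the point $\lambda v$. Choose $z_0,z_1\in Z$ lying over $\tau=0$ and $\tau=1$. For $z=(\tau,c_1,\dots,c_D)$, write $W(z):=c_1*\dots*c_D$ and $\Sigma(z):=c_1+\dots+c_D$. Set
\[
C':=\{W(z)*W(z_0)^{-1}\mid z\in Z\},\qquad v':=W(z_1)*W(z_0)^{-1}.
\]
The statement follows from Lemma \ref{lemma: words}, with $e:=\Sigma(z)-\Sigma(z_0)-\tau\lambda v$.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop: tangent}
Consider one of the following two situations.
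\begin{enumerate}[I.]
\item $1\le k<\infty$, $\kappa:=50(n+k)$, $H$ is a local group of $C^\kappa$ bisections, and $C\subset H$ is a continuum in $E^\kappa$ with $|C|_\kappa\le1/\varepsilon$.
\item $k=\omega$, a radius $\sigma$ is fixed, $H$ is a local group of analytic bisections, and $C\subset H$ is a continuum in $E^0$ with $\|C\|_\sigma\le1$.
\end{enumerate}
Assume that $0\in C$ and $|C|_0\le\varepsilon$, where $\varepsilon>0$ is smaller than a constant independent of $H$ and $C$. Then for each $v\in C$ there is an infinitesimal transformation $X$ of $H$ of class $C^k$ with
\[
|X-v|_0\le\varepsilon^{6/5}.
\]
\end{proposition}

\begin{proof}
Put
\[
\varepsilon_0:=\varepsilon,\qquad\varepsilon_{j+1}:=\varepsilon_j^{3/2},\qquad\lambda_j:=\tfrac12\varepsilon_j^{1/2}.
\]
In case II, also put $\theta_j:=\frac1{10(j+1)^2}$, $\sigma_0:=\sigma$ and $\sigma_{j+1}:=(1-2\theta_j)\sigma_j$, so that $\sigma_j\ge2\sigma/3$ for all $j$. By Montel's theorem, all the $C^l$ topologies agree on a set that is bounded on a tube.

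Starting from $C_0:=C$ and $v_0:=v$, we construct continua $C_j\subset H$ containing $0$ and points $v_j\in C_j$ such that
\begin{equation}\label{eq: low}
|C_j|_0\le\varepsilon_j,\qquad|v_{j+1}-\lambda_jv_j|_0\le\varepsilon_j^{7/4},
\end{equation}
\begin{equation}\label{eq: high}
|C_j|_\kappa\le1/\varepsilon_j\ \text{ in case I},\qquad\|C_j\|_{\sigma_j}\le1\ \text{ in case II}.
\end{equation}
The pair $(C_{j+1},v_{j+1})$ is obtained by applying Corollary \ref{cor: roots} to $C_j$, $v_j$, $\lambda_j$ and a suitable map $P$. For \eqref{eq: low}, it is enough to check that
\begin{equation}\label{eq: errors}
|e|_0+|e'|_0\le\varepsilon_j^{7/4},
\end{equation}
because $\lambda_j\varepsilon_j+\varepsilon_j^{7/4}\le\varepsilon_{j+1}$. Below, the implicit constants do not depend on $j$.\\

\emph{Step 1: the induction in case I.} Let $\delta:=\varepsilon_j^{3/\kappa}$, and choose a $\delta$-net in $M$ with $\lesssim\delta^{-n}$ points. Let $Pu$ be the list of the derivatives of $u$ of order less than $\kappa$ at these points. Then $D\lesssim\varepsilon_j^{-6n/\kappa}$, and Taylor's formula gives $|u|_0\lesssim\varepsilon_j^3|u|_\kappa$ for $u\in\ker P$. By \eqref{eq: interpolation}, we have $|C_j|_1\lesssim\varepsilon_j^{1-2/\kappa}$. Since $(6n+2)/\kappa\le0.12$,
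\[
D\lesssim\varepsilon_j^{-0.12},\qquad D|C_j|_1\lesssim\varepsilon_j^{0.88}.
\]
So the corollary applies, and
\[
|e|_0\lesssim\varepsilon_j^3\,D\,\varepsilon_j^{-1}\lesssim\varepsilon_j^{1.88},\qquad|e'|_0\lesssim\varepsilon_j^{1.76},\qquad|C_{j+1}|_\kappa\lesssim D\varepsilon_j^{-1}\lesssim\varepsilon_j^{-1.12},
\]
where the last estimate uses Lemma \ref{lemma: words}. For small $\varepsilon$, this proves \eqref{eq: errors} and \eqref{eq: high}.\\

\emph{Step 2: the induction in case II.} Write $L:=\log(1/\varepsilon_j)=(3/2)^j\log(1/\varepsilon)$. Cover $M$ by finitely many coordinate polydiscs, centred on $M$, whose doubles lie in $M_{\sigma/2}$. Let $Pu$ be the list of the Taylor coefficients of $u$ at their centres, of degree at most $5L$ in each variable. Then $D\lesssim L^{2n}$. The Cauchy estimates give $|u|_0\lesssim2^{-5L}\|u\|_{\sigma/2}\le\varepsilon_j^3\|u\|_{\sigma/2}$ for $u\in\ker P$. They also give $|C_j|_{100}\lesssim1$, whence $|C_j|_1\lesssim\varepsilon_j^{0.99}$. So the corollary applies and \eqref{eq: errors} holds.

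By Lemma \ref{lemma: analytic words}(a), we have $\|C_j\|_{(1-\theta_j)\sigma_j}\le\varepsilon_j^{\theta_j}$. Since $\theta_j\ge cL^{-1/2}$ for a universal $c>0$,
\[
2D\varepsilon_j^{\theta_j}/\theta_j\lesssim L^{2n+1/2}e^{-c\sqrt L}.
\]
The right-hand side tends to $0$ with $\varepsilon$, uniformly in $j$. Thus $2KD\varepsilon_j^{\theta_j}\le\theta_j\sigma_j\le 1$, and Lemma \ref{lemma: analytic words}(b) gives $\|C_{j+1}\|_{\sigma_{j+1}}\le1$.\\

\emph{Step 3: convergence.} Let $N_j:=(\lambda_0\cdots\lambda_{j-1})^{-1}=2^j\varepsilon/\varepsilon_j$ and
\[
\Delta_j:=N_{j+1}v_{j+1}-N_jv_j=N_{j+1}(v_{j+1}-\lambda_jv_j).
\]
By \eqref{eq: low}, $|\Delta_j|_0\le2^{j+1}\varepsilon\,\varepsilon_j^{1/4}$. In case I, \eqref{eq: high} gives $|\Delta_j|_\kappa\le2^{j+2}\varepsilon_j^{-3}$. As $(k+1)/\kappa\le1/50$, interpolation yields $|\Delta_j|_{k+1}\lesssim2^j\varepsilon_j^{0.18}$. In case II, we have $\|\Delta_j\|_{\sigma/2}\le2^{j+2}\varepsilon_j^{-3/2}$, and Lemma \ref{lemma: analytic words}(a) with $\theta=9/10$ yields $\|\Delta_j\|_{\sigma/20}\lesssim2^j\varepsilon_j^{0.07}$.

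In both cases $N_jv_j$ converges in $C^{k+1}$ to a section $X$, which is an infinitesimal transformation by Lemma \ref{lemma: flows}. Finally,
\[
|X-v|_0\le\sum_{j\ge0}2^{j+1}\varepsilon\,\varepsilon_j^{1/4}\lesssim\varepsilon^{5/4},
\]
so $|X-v|_0\le\varepsilon^{6/5}$ for small $\varepsilon$.
\end{proof}

\section{Dimension}\label{sect: dimension}

We now prove the main theorem, and then specialize it to the analytic case.

\subsection{The dimension inequality}

\begin{theorem}\label{thm: main}
Let $\Gamma$ be a local group of $C^r$ bisections of $G$, or a group of $C^r$ bisections of a Lie groupoid $\mathcal G\rightrightarrows M$, with the topology of uniform convergence. If $1\le k<\infty$ and $r>50(n+k)$, or if $r=k=\omega$, then
\[
\dim\Gamma\le\rk_k\Gamma.
\]
In particular, if $\Gamma$ has a connected subset with more than one point, then $\rk_k\Gamma\ge1$.
\end{theorem}

\begin{proof}
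The last assertion follows from the inequality and (T3). To prove the inequality, we may assume that $p:=\rk_k\Gamma$ is finite. Let $\mathfrak g$ be the span of the infinitesimal transformations of class $C^k$. By the Hahn--Banach theorem and the equivalence of norms on $\mathfrak g$, there is a bounded linear map $\pi\colon E^0\to\R^p$ with
\begin{equation}\label{eq: projection}
|X|_1\le|\pi(X)|\qquad\text{for all }X\in\mathfrak g.
\end{equation}
Let $0<\delta<\min(1,\rho/2)$, to be chosen small in terms of $\pi$, and put $\Gamma_\delta:=\{u\in\Gamma\mid|u|_1<\delta\}$. Let $H$ be the $C^\kappa$-closure of the local group $\Gamma\cap\mathcal U$, where $\kappa:=50(n+k)$ if $k$ is finite and $\kappa:=\omega$ otherwise.\\

\emph{Step 1: reduction to compact sets.} The set $\Gamma_\delta$ is a countable union of sets $B$ that are bounded in $E^{\kappa+1}$, respectively satisfy $\|B\|_\sigma\le1$ for some $\sigma$. Let $Y$ be the uniform closure of such a set. By the theorem of Arzel\`a--Ascoli, respectively of Montel, $Y$ is compact for $|\cdot|_\kappa$, respectively for $\|\cdot\|_{\sigma/2}$. Hence this norm induces the uniform topology on $Y$, and $Y\subset H$.

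For $g\in\Gamma$, the set $\Gamma_\delta*g$ contains a $C^1$-neighbourhood of $g$ in $\Gamma$. The $C^1$ topology is second countable, so countably many such sets cover $\Gamma$. Right translation by $g$ is injective and continuous for the uniform topology. Thus $\Gamma$ lies in a countable union of compact sets, each homeomorphic to some $Y$. By (T1), it suffices to prove that $\dim Y\le p$. By (T2), it suffices to prove that $\pi$ is not constant on any non-degenerate continuum in $Y$.\\

\emph{Step 2: the fibres of $\pi$.} Suppose that $\pi$ is constant on a non-degenerate continuum $Y'\subset Y$, and fix $c\in Y'$. Then $Y'*c^{-1}\subset H$ is a non-degenerate continuum containing $0$. If $k$ is finite, it is compact in $E^\kappa$. If $k=\omega$, it is bounded by $1$ on some tube, by \eqref{eq: product} and the equicontinuity of $Y$ on $M_{\sigma/2}$. By (T4), it contains continua $C\ni0$ for which $\varepsilon:=|C|_0$ is positive and arbitrarily small. Proposition \ref{prop: tangent} applies to these.

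Choose $v\in C$ with $|v|_0=\varepsilon$. Infinitesimal transformations of $H$ are infinitesimal transformations of $\Gamma$, so there is $X\in\mathfrak g$ with $|X-v|_0\le\varepsilon^{6/5}$. Since $|c|_0\le\delta$, formula \eqref{eq: product} gives
\[
|v*c-c-X|_0\lesssim|v-X|_0+|X\circ\varphi_c-X|_0+\delta|v|_0\lesssim\varepsilon^{6/5}+\delta|X|_1.
\]
As $v*c\in Y'$, we have $\pi(v*c-c)=0$. Hence \eqref{eq: projection} implies
\[
|X|_1\le K_\pi\big(\varepsilon^{6/5}+\delta|X|_1\big),
\]
where $K_\pi$ is independent of $\delta$ and $\varepsilon$. If $\delta\le1/2K_\pi$, it follows that
\[
\varepsilon-\varepsilon^{6/5}\le|X|_1\le2K_\pi\varepsilon^{6/5}.
\]
This is false for small $\varepsilon$.
\end{proof}

\subsection{Analytic groups and singular subalgebroids}

Let $\Gamma$ be a (local) group of analytic bisections, and let $\mathfrak g(\Gamma)$ be the set of its infinitesimal transformations of class $C^\omega$. It is a Lie algebra. Indeed, for $X,Y\in\mathfrak g(\Gamma)$ one applies Lemma \ref{lemma: flows} in the closure of $\Gamma$, to the product of $\exp(X/j)$ and $\exp(Y/j)$ with $N_j=j$, and to their commutator with $N_j=j^2$.

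\begin{corollary}\label{cor: closed analytic}
If $\Gamma$ is $C^\omega$-closed, then $\dim\Gamma=\dim\mathfrak g(\Gamma)$. In particular, a closed subgroup of $\Diff^\omega(M)$ either contains a non-trivial flow or is totally disconnected.
\end{corollary}

\begin{proof}
One inequality is Theorem \ref{thm: main}. Conversely, let $X_1,\dots,X_p\in\mathfrak g(\Gamma)$ be linearly independent. The map $\lambda\mapsto\exp(\lambda_1X_1)*\dots*\exp(\lambda_pX_p)$ has injective differential at $0$, so it embeds a $p$-dimensional cube in $\Gamma$.
\end{proof}

Recall that a singular subalgebroid is an involutive, locally finitely generated $C^\infty(M)$-submodule $\mathcal B$ of the smooth sections of $A$. Its holonomy groupoid comes with a morphism $\Phi\colon H(\mathcal B,G)\to AC(G)$ to the associative completion of $G$ \cite{TZ}.

\begin{corollary}\label{cor: subalgebroid}
The $C^\infty(M)$-module $\mathcal B_\Gamma$ generated by $\mathfrak g(\Gamma)$ is a singular subalgebroid of $A$, and it is non-zero if $\dim\Gamma>0$. The image of $\Phi\colon H(\mathcal B_\Gamma,G)\to AC(G)$ lies in the subgroupoid generated by the arrows of the bisections in $\overline\Gamma{}^\omega$.
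\end{corollary}

\begin{proof}
Involutivity follows from the Leibniz rule, since $\mathfrak g(\Gamma)$ is a Lie algebra. The ring of analytic functions on $M$ is Noetherian \cite{Frisch}, so $\mathcal B_\Gamma$ is generated by finitely many $X_1,\dots,X_p\in\mathfrak g(\Gamma)$. It is non-zero when $\dim\Gamma>0$, by Theorem \ref{thm: main}. By \cite{TZ}, the holonomy groupoid can be computed from the atlas generated by the path-holonomy bisubmersion $(\lambda,x)\mapsto\exp(\sum_i\lambda_iX_i)(x)$, with $\lambda$ in a small ball. Each of these bisections is a power of $\exp(\sum_i\lambda_iX_i/j)$ with $j$ large, hence lies in $\overline\Gamma{}^\omega$.
\end{proof}

\section{Examples}\label{sect: examples}

In \S\ref{subsec: symmetry}, we apply the theorem to symmetry groups. In \S\ref{subsec: threshold} and \S\ref{subsec: no flows}, we show that it fails in low regularity and in class $C^\infty$.

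\subsection{Symmetry groups}\label{subsec: symmetry}

\begin{example}
Let $\mathcal S$ be any family of tensor fields, regular foliations and closed subsets of $M$. Preserving $\mathcal S$ is a $C^1$-closed condition. So, for every finite $k\geq 1$, the dimension of the group of smooth automorphisms of $\mathcal S$ is at most the number of independent $C^k$ vector fields whose flows preserve $\mathcal S$. The dimension of the group of analytic automorphisms is exactly the number of independent analytic ones. No ellipticity or finite type condition is needed.
\hfill$\bigtriangleup$
\end{example}

\begin{example}
The gauge group of a foliated bundle with fibre $M$ over a connected base is the centralizer of its holonomy group $\Lambda\subset\Diff^\infty(M)$. If, for some finite $k\geq 1$, no non-zero $C^k$ vector field is $\Lambda$-invariant, then the gauge group is totally disconnected, even in the uniform topology.
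\hfill$\bigtriangleup$
\end{example}

\subsection{Groups of low regularity}\label{subsec: threshold}

Both counterexamples use the following observation.

\begin{remark}\label{rem: proper}
Let $\xi$ be a non-trivial compactly supported flow on an interval, and let $(a,b)$ be the orbit of a point $y_0$. If $\xi(\tau_j)$ converges uniformly to a homeomorphism $h$, then $h$ fixes $a$ and $b$, so $h(y_0)\in(a,b)$ and $\tau_j$ converges. Hence $\xi$ is a closed embedding of $\R$ in the homeomorphism group.
\end{remark}

The first one is a copy of a subgroup of $L^2([0,1],\Z)$ that consists of differentiable maps.

\begin{theorem}\label{thm: threshold}
If $1\le r<(n-1)/2$, then $\Diff^r(M)$ has a non-trivial abelian subgroup, arcwise connected in the $C^r$ topology, whose closure in the homeomorphism group of $M$ has no non-trivial one-parameter subgroup.
\end{theorem}

\begin{proof}
Put $m:=n-1$. Let $e_0,e_1,\dots$ be the real trigonometric orthonormal basis of $L^2(\mathbb T^m)$, ordered by frequency, so that $|e_l|_r\lesssim(1+l)^{r/m}$. Let $h_0,h_1,\dots$ be the Haar basis of $L^2([0,1])$. Thus $h_0=1$, and for $0\le i<2^j$ the function $h_{2^j+i}$ has mean zero, support $[i2^{-j},(i+1)2^{-j}]$, and absolute value $2^{j/2}$ there. Let $U$ be the isometry with $Uh_l=e_l$, and set
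\[
f_\tau:=U\mathbf 1_{[0,\tau]}=\sum_l\langle\mathbf 1_{[0,\tau]},h_l\rangle\,e_l,\qquad\tau\in[0,1].
\]
At most one term with $2^j\le l<2^{j+1}$ is non-zero, and its $C^r$ norm is $\lesssim2^{-j/2}2^{jr/m}$. As $r<m/2$, the series converges in $C^r$, uniformly in $\tau$. So $f_\tau$ is a continuous path in $C^r(\mathbb T^m)$ from $0$ to $e_0$, and the additive group $\Lambda$ that it generates is arcwise connected. The uniform closure $\overline\Lambda$ lies in $U(L^2([0,1],\Z))$. Hence no non-zero element is divisible in $\overline\Lambda$ by all positive integers.

Embed $\mathbb T^m\times(0,1)$ as an open subset of a ball in $M$, and let $\xi$ be a non-trivial compactly supported smooth flow on $(0,1)$. Let a function $f$ act on $M$ by $(x,y)\mapsto(x,\xi(f(x))(y))$, extended by the identity. This embeds $\Lambda$ continuously in $\Diff^r(M)$. By the argument of Remark \ref{rem: proper}, applied uniformly in $x\in\mathbb T^m$, the closure of the image in the homeomorphism group is the image of $\overline\Lambda$. Since one-parameter subgroups are divisible, it contains no non-trivial one.
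\end{proof}

\subsection{A closed connected group without flows}\label{subsec: no flows}

\begin{theorem}\label{thm: no flows}
The group $\Diff^\infty(M)$ has a non-trivial abelian subgroup that is closed and connected in the $C^\infty$ topology, and contains the flow of no non-zero smooth vector field.
\end{theorem}

By Theorem \ref{thm: main}, the $C^k$-closure of this group does contain a flow, for every finite $k$. The construction takes place on an interval. In this subsection, $|g|_l$ denotes the $C^l$ norm of $g-\Id$ when $g$ is a diffeomorphism.

The building block is a flow that is much smoother at integer times than in between. This mechanism is due to Sergeraert \cite{Sergeraert}; see also \cite{Eynard} for its implementation by conjugation.

\begin{lemma}\label{lemma: block}
Let $1\le k\le l$ and $T\geq 1$ be integers, and let $\delta>0$. Every open interval contains the support of a smooth vector field $Y$ whose flow $\theta$ satisfies:
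\begin{enumerate}[(a)]
\item $|\theta(\tau)|_k\le\delta$ for all real $|\tau|\le T$,
\item $|\theta(\tau)|_l\le\delta$ for all integers $|\tau|\le T$,
\item $|Y|_{k+2}\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose points $a<b<c<d$ in the interval and a smooth function $\beta\ge0$ with $\{\beta>0\}=(a,b)\cup(c,d)$. Scale $\beta$ so that the flow $R^\infty$ of $\beta\partial_x$ satisfies $|R^\infty_\tau|_l\le\delta/2$ for $|\tau|\le T$. Let $\psi$ be a smooth function with values in $[0,1]$, compactly supported in $(a,d)$ and equal to $1$ near $[b,c]$. For large $q$, let $R^q$ be the flow of $\beta_q:=\beta+\psi/q$. It converges to $R^\infty$ in $C^\infty$ for bounded times. Let $\vartheta_q$ be a primitive of $1/\beta_q$ on $(a,d)$, so that $\vartheta_q\circ R^q_\tau=\vartheta_q+\tau$. Define
\[
f_q:=q^{-k-1/2}\,\psi\sin(2\pi\vartheta_q),\qquad h_q(x):=R^q_{f_q(x)}(x),\qquad\theta(\tau):=h_q^{-1}\circ R^q_\tau\circ h_q.
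\]
On the support of $\psi$ we have $\beta_q\ge1/q$, so the $j$-th derivative of $\sin(2\pi\vartheta_q)$ is $O(q^j)$ there. Hence $h_q\to\Id$ in $C^k$. For large $q$, it follows that $h_q$ is a diffeomorphism and that (a) holds.

Let $\Sigma\subset\{\beta>0\}$ be a compact set containing $R^q_{\tau'}(\operatorname{supp}\psi')$ for all $|\tau'|\le T$ and all large $q$. Let $|\tau|\le T$ be an integer. If $x\notin\Sigma$, then $\psi$ is constant between $x$ and $R^q_\tau(x)$. Thus $f_q(R^q_\tau(x))=f_q(x)$, and $\theta(\tau)(x)=R^q_\tau(x)$. On compact subsets of $\{\beta>0\}$, all derivatives of $\vartheta_q$ are bounded uniformly in $q$, so $h_q\to\Id$ in $C^\infty$ there. Since $R^\infty$ preserves $\{\beta>0\}$, we get $\theta(\tau)\to R^\infty_\tau$ in $C^\infty$ on $\Sigma$ as well. This proves (b).

The generator of $\theta$ is $Y=(\beta_q\circ h_q)/h_q'$. On the middle third of $[b,c]$, we have $h_q=\Id+f_q/q$ and
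\[
Y=q^{-1}\big(1+2\pi q^{-k-1/2}\cos(2\pi\vartheta_q)\big)^{-1}.
\]
This function has period $1/q$ and oscillation at least $q^{-k-3/2}$. Each of its derivatives vanishes somewhere in every period, so the mean value theorem gives $\sup|Y^{(k+2)}|\ge q^{k+2}q^{-k-3/2}\ge1$.
\end{proof}

We now let countably many such flows act on disjoint intervals, with times indexed by a tree. Further flows force each time to be a limit of rescaled later times, and this rules out one-parameter subgroups. Connectedness is obtained from a path whose jumps are filled in by paths with jumps, and so on. This recalls the connected sets without continua of Kuratowski and Sierpi\'nski \cite{KS}.

\begin{proof}[Proof of Theorem \ref{thm: no flows}]
It suffices to construct the group among the smooth diffeomorphisms $g$ of $[0,1]$ supported in $[1/3,2/3]$. Indeed, these embed as a closed subgroup of $\Diff^\infty(M)$, acting on a coordinate ball by $y\mapsto g(|y|)y/|y|$.\\

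\emph{Step 1: the data.} Let $\mathcal T$ be the tree of finite sequences of positive integers, with root $\emptyset$. The length of $\mu\in\mathcal T$ is denoted $|\mu|$, its children are the sequences $\mu m$ with $m\ge1$, and $\mathcal T_\mu$ consists of $\mu$ and its descendants. Fix an injection $i\colon\mathcal T\to\mathbb N$ with $i(\nu)>|\nu|$. Choose pairwise disjoint non-degenerate compact intervals $I_\nu$ and $I_\nu'$ in $(1/3,2/3)$.

Let $\theta_\emptyset$ be a non-trivial smooth flow supported in $I_\emptyset$, with generator $Y_\emptyset$, and let $T_\emptyset:=1$. For $\nu=\mu m$, choose recursively:
\begin{itemize}
\item a smooth flow $\xi_\nu$ supported in $I'_\nu$, whose generator $Z_\nu$ satisfies $|Z_\nu|_0=m$;
\item an integer $N_\nu\ge m$ such that $|\xi_\nu(\tau)|_{i(\nu)}\le2^{-i(\nu)}$ for $|\tau|\le1/N_\nu$, and $T_\nu:=N_\nu T_\mu$;
\item a flow $\theta_\nu$ supported in $I_\nu$, with generator $Y_\nu$, given by Lemma \ref{lemma: block} for $k=|\nu|$, $l=i(\nu)$, $T=T_\nu$ and $\delta=2^{-i(\nu)}$;
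\item a number $\alpha_\nu\in(0,1)$ such that $J_\nu:=\{\tau\mid N_\nu\tau+\alpha_\nu\in\Z\}$ is disjoint from $J_{\mu m'}$ for all $m'<m$.
\end{itemize}
For $x\in\R^{\mathcal T}$, define a homeomorphism of $[0,1]$ by
\[
g(x):=\begin{cases}
\theta_\nu(x_\nu)&\text{on }I_\nu,\\
\xi_\nu(x_\mu-x_\nu/N_\nu)&\text{on }I_\nu',\text{ for }\nu=\mu m,\\
\Id&\text{elsewhere.}
\end{cases}
\]
The map $g$ is a homomorphism. Let $L$ be the abelian group of those $g(x)$ that are smooth diffeomorphisms. By Remark \ref{rem: proper}, $L$ is closed in the group of smooth diffeomorphisms, and each $x_\nu$ is a continuous function on $L$.\\

\emph{Step 2: $L$ contains no flow.} A smooth flow in $L$ has the form $\tau\mapsto g(\tau x)$. Its generator equals $x_\nu Y_\nu$ on $I_\nu$ and $(x_\mu-x_\nu/N_\nu)Z_\nu$ on $I_\nu'$. Fix $\mu$. The generator has finite $C^{|\mu|+3}$ norm, so $x_{\mu m}$ is bounded in $m$ by Lemma \ref{lemma: block}(c). The generator is also bounded, so $x_\mu-x_{\mu m}/N_{\mu m}\to0$ as $m\to\infty$. Since $N_{\mu m}\to\infty$, we get $x_\mu=0$. The flow is therefore trivial.\\

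It remains to find a connected subset $W\subset L$ containing $\Id$ and another point. The closure of the group generated by $W$ then has all the required properties.\\

\emph{Step 3: admissible points.} Call $x$ \emph{admissible} if $x_\emptyset\in[0,1]$ and, for every $\nu=\mu m$, either
\begin{equation}\label{eq: rounding}
x_\nu=\lfloor N_\nu x_\mu+\alpha_\nu\rfloor,
\end{equation}
or $x_\mu\in J_\nu$ and $x_\nu\in[N_\nu x_\mu+\alpha_\nu-1,\ N_\nu x_\mu+\alpha_\nu]$. By induction, an admissible point satisfies $0\le x_\nu\le T_\nu$ and $|x_\mu-x_\nu/N_\nu|\le1/N_\nu$. Hence, for $\nu\ne\emptyset$ and $l\le i(\nu)$,
\begin{equation}\label{eq: tail}
\big|g(x)|_{I_\nu\cup I_\nu'}\big|_l\le2^{-i(\nu)}\qquad\text{if }x_\nu\in\Z\text{ or }|\nu|\ge l.
\end{equation}
If $x_{\mu m}\notin\Z$, then $x_\mu\in J_{\mu m}$. This determines $m$ and forces $x_\mu\notin\Z$. So an admissible point has at most one non-integer coordinate of each length. For fixed $l$, estimate \eqref{eq: tail} thus holds for all but finitely many $\nu$. Therefore $g(x)$ is a smooth diffeomorphism, i.e.\ $g(x)\in L$.\\

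\emph{Step 4: segments.} A \emph{segment at $\mu$} is a family of admissible points $x^\tau$, with $\tau\in[a,a+1]$ and $a\in\Z$, such that:
\begin{itemize}
\item $x^\tau_\mu=\tau$,
\item the coordinates outside $\mathcal T_\mu$ do not depend on $\tau$,
\item the coordinates of all proper descendants of $\mu$ are given by the rule \eqref{eq: rounding}.
\end{itemize}
There is a unique segment at $\emptyset$. It starts at $x^0=0$, and $g$ is not constant on it.

Along a segment at $\mu$, the coordinates of the proper descendants of $\mu$ are right-continuous integer-valued step functions of $\tau$. By \eqref{eq: tail}, the path $\tau\mapsto g(x^\tau)$ is therefore right-continuous with left limits in the $C^\infty$ topology. It is continuous at $\tau$ unless $\tau\in J_\nu$ for a child $\nu$ of $\mu$, which is then unique. At such a $\tau$, only coordinates in $\mathcal T_\nu$ jump. Freeze the others and let $x_\nu$ run through $[N_\nu\tau+\alpha_\nu-1,\ N_\nu\tau+\alpha_\nu]$. This defines a segment at $\nu$, which we call a \emph{successor} of the given one. Its two ends are mapped by $g$ to the left limit and to the value of the path at $\tau$.

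Consider all segments obtained from the one at $\emptyset$ by repeatedly taking successors. Let $W\subset L$ be the closure of the union of their images under $g$.\\

\emph{Step 5: $W$ is connected.} Let $f\colon W\to\{0,1\}$ be continuous, and suppose that $f\circ g$ is not constant on one of our segments. Then $\tau\mapsto f(g(x^\tau))$ has a discontinuity, so $f\circ g$ is not constant on some successor. Iterating, we obtain successive segments at nodes $\mu_1,\mu_2,\dots$ with $|\mu_j|\ge j$, and points $g_j,g_j'$ in the image of the $j$-th one with $f(g_j)=0$ and $f(g_j')=1$.

All the diffeomorphisms $g_m,g'_m$ with $m\ge j$ agree outside the intervals $I_\nu,I_\nu'$ with $\nu\in\mathcal T_{\mu_j}$. On these intervals they are $2^{-j}$-close to the identity in $C^j$, by \eqref{eq: tail}. So the sequence $g_1,g_1',g_2,g_2',\dots$ converges in $C^\infty$ to a diffeomorphism, which lies in $W$. This contradicts the continuity of $f$.

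Thus $f\circ g$ is constant on each segment. Each segment shares a point with each of its successors, so $f$ is constant on a dense subset of $W$, and hence on $W$.
\end{proof}

\end{document}
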